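\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\td}{\tilde\delta}
\newcommand{\rd}{\,\mathrm{d}}

\title{A complete class theorem for a multivariate normal mean\\ when the scale is unknown}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a complete class theorem for estimating a normal mean vector with unknown variance under scaled quadratic loss. The limits of admissible estimators are exactly the estimators that satisfy an acyclicity condition. In contrast to the known variance case, admissible estimators need not be generalized Bayes. In every dimension $p\ge3$ there are admissible minimax estimators that are not generalized Bayes on any open set, and others that equal the positive-part James--Stein estimator outside an event of arbitrarily small probability.

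\medskip\noindent
\emph{MSC 2020:} Primary 62C07, 62C15; secondary 62C20.\\
\emph{Keywords:} admissibility, complete class, generalized Bayes estimators, minimaxity.
\end{abstract}

\section{Introduction}
We determine which estimators of a normal mean vector can be approximated by admissible ones when the variance is unknown. The observations are independent,
\begin{equation}
X\sim N_p(\theta,\sigma^2I_p),\qquad S\sim\sigma^2\chi^2_n,\qquad p,n\ge1,
\end{equation}
and, with $\eta=1/\sigma^2$ and $\omega=(\theta,\eta)$, the risk of an estimator $\delta$ is
\begin{equation}
R(\omega,\delta)=E_\omega\bigl[\eta\|\delta(X,S)-\theta\|^2\bigr].
\end{equation}
This is the canonical form of the full rank linear model, in which $\|x-\theta\|^2+s$ is the residual sum of squares at $\theta$.

For known variance the theory of admissibility has two halves. The first says that every admissible estimator is generalized Bayes, and hence analytic (Sacks, 1963; Brown, 1971; Berger and Srinivasan, 1978). Thus an admissible estimator that vanishes with positive probability vanishes identically, which excludes the positive-part James--Stein estimator and the usual variable selection rules. The second half, due to Brown (1971), gives criteria for a generalized Bayes estimator to be admissible.

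For unknown variance, progress has been on the second half. Maruyama and Strawderman (2021), our starting point, proved admissibility for a family of improper hierarchical priors, some of which give minimax estimators. Maruyama and Strawderman (2023) found the boundary of admissibility within that family. Maruyama and Strawderman (2020) treat admissibility among equivariant estimators, and a manuscript of Brown and Han gives other sufficient conditions on the prior. We know of no counterpart of the first half. We show that it is false for unknown variance, even among minimax estimators, and we find what replaces it.

Draw an arrow from a data point $z$ to a data point $z'$ if the estimate made at $z$ has a smaller residual sum of squares for $z'$ than for $z$ itself. Call the estimator \emph{acyclic} if, apart from a null set, the arrows form no cycle. Our main result, Theorem \ref{thm.closure}, is that the acyclic estimators are exactly the almost everywhere limits of admissible estimators. Under a local analyticity condition, an acyclic estimator is even \emph{equal} to an admissible one outside an event of arbitrarily small probability (Theorem \ref{thm.match}). This applies to the lasso and to least squares after selection by AIC or BIC.

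The phenomenon survives minimaxity. For $p\ge3$ put
\begin{equation}\label{aaa}
a_*=\frac{p-2}{n+2},\qquad a_-=\frac43a_*,\qquad a_+=\frac53a_*.
\end{equation}
The discontinuous estimator
\begin{equation}\label{example}
\left(1-\frac{a}{\|X\|^2/S+1+a}\right)X,\qquad
a=\begin{cases}a_-&\text{if }S(\|X\|^2+S)^{a_-}<1,\\ a_+&\text{otherwise,}\end{cases}
\end{equation}
is admissible and minimax for all $p\ge3$ and $n\ge1$. We also obtain admissible minimax estimators that are nowhere generalized Bayes. Others coincide with $(1-a_*S/\|X\|^2)_+X$ with probability at least $1-\epsilon$, uniformly on any given compact set of parameters.

Several ideas are borrowed. Letting the parameter escape to infinity, so as to fix a procedure on a half-space, is the argument of Birnbaum (1955) and Stein (1956) for tests. Working through the sample space in stages is the stepwise Bayes method of Hsuan (1979) and Brown (1981). Acyclicity is formally a revealed preference axiom, as in Houthakker (1950) and Afriat (1967). The main technical step here is to fix a nonconstant estimator on a curved region. We advance in thin layers, as in Holmgren's uniqueness theorem, using priors whose Bayes rules match the estimator up to an exponentially small error.

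Section \ref{sec.adm} contains the complete class theorem, Section \ref{sec.mini} the minimax results, and Section \ref{sec.cr} some comments. The lemmas are proved in the appendices.

\section{Admissibility of acyclic estimators}\label{sec.adm}
We represent the data by $z=(x,t)$, where $t=\|x\|^2+s$. The sample space is $\Z=\{t>\|x\|^2\}\subset\R^{p+1}$, and ``a.e.'' refers to Lebesgue measure. Put
\[
q(z,\theta)=\|x-\theta\|^2+s=\nu_\theta\cdot z+\|\theta\|^2,\qquad \nu_\theta=(-2\theta,1).
\]
The density $f(z\mid\omega)$ is a constant times $\eta^{(p+n)/2}s^{n/2-1}e^{-\eta q(z,\theta)/2}$. For an estimator $\delta$ define the open half-space
\begin{equation}
H(z)=\{z'\in\R^{p+1}:\nu_{\delta(z)}\cdot(z'-z)<0\}.
\end{equation}
Its intersection with $\Z$ is the bounded set of $z'$ with $q(z',\delta(z))<q(z,\delta(z))$. A \emph{chain} is a sequence $z_0,\dots,z_m$ in $\Z$, $m\ge1$, with $z_{j+1}\in H(z_j)$ for $0\le j<m$. It is a \emph{cycle} if $z_m=z_0$. The estimator is \emph{acyclic} if some subset of $\Z$ of full measure contains no cycle.

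\begin{thm}\label{thm.closure}
For a measurable estimator $\delta$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\delta$ is acyclic.
\item[(ii)] $\delta$ is the a.e.\ limit of a sequence of admissible estimators.
\item[(iii)] $\delta$ is the a.e.\ limit of a sequence of Bayes estimators for finitely supported priors.
\end{enumerate}
The acyclic estimators form the smallest complete class that is closed under a.e.\ convergence.
\end{thm}

For a prior $G$ write
\[
m_G=\int\eta f\rd G,\qquad \delta_G=\frac1{m_G}\int\theta\eta f\rd G,\qquad
M_G=\int\eta^{(p+n)/2}e^{-\eta q/2}\rd G.
\]
When finite, $M_G$ is convex and analytic in $z$, and $-\nabla M_G$ is a positive multiple of $\nu_{\delta_G}$. The next definition retains only this local form.

We call $\delta$ \emph{regular} at $z_0$ if there are a linear subspace $\Xi\subset\R^{p+1}$, with orthogonal projection $\Pi$, and a real analytic function $V$ near $\Pi z_0$ in $\Xi$, with negative definite Hessian, such that
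\begin{equation}\label{regular}
\nabla V(\Pi z)\text{ is a positive multiple of }\nu_{\delta(z)}\text{ for all $z$ near }z_0.
\end{equation}
It is enough that the Hessian be negative definite on the vectors orthogonal to $\nabla V$, since $V$ may be replaced by $-e^{-\kappa V}$ with $\kappa$ large.

\begin{thm}\label{thm.match}
Let $\delta$ be regular at almost every point. Then $\delta$ is acyclic if and only if, for every compact $\cP\subset\R^p\times(0,\infty)$ and every $\epsilon>0$, there is an admissible estimator $\td$ with
\begin{equation}\label{match}
\sup_{\omega\in\cP}P_\omega(\td\ne\delta)<\epsilon.
\end{equation}
\end{thm}

The hypotheses hold for the usual penalized estimators.

\begin{lemma}\label{lem.pen}
Suppose that $\delta(z)$ minimizes $F(q(z,\theta),\theta)$ over $\theta$ for each $z$, where $F$ is real valued and strictly increasing in its first argument. Then $\delta$ is acyclic. Suppose also that $F$ is semialgebraic, and that $\R^p$ is a finite union of semialgebraic sets $\Theta_j$, each relatively open in an affine subspace, such that $F$ is analytic with $\partial_1F>0$ on $(0,\infty)\times\Theta_j$. Then $\delta$ is regular a.e.
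\end{lemma}

Let $\beta$, an invertible linear function of $\theta$, be the vector of regression coefficients. The choices $F=q+\lambda\|\beta\|_1$, $\sqrt q+\lambda\|\beta\|_1$ and $q\exp(\lambda\|\beta\|_0)$ give the following.

\begin{corollary}
For every full rank design, the lasso and the square-root lasso with fixed tuning parameter, and least squares after subset selection by AIC or BIC, can each be matched by admissible estimators in the sense of \eqref{match}.
\end{corollary}

We now state the lemmas needed for the two theorems. The first is the condition of Stein (1955) and Farrell (1968). Put $\Delta(G,\delta)=\int\|\delta-\delta_G\|^2m_G\rd z$.

\begin{lemma}\label{lem.stein}
The admissible estimators form a complete class. If $R(\omega_0,\delta)<\infty$, then $\delta$ is admissible if and only if $\inf_G\Delta(G,\delta)=0$, the infimum being over finitely supported measures with $G(\{\omega_0\})\ge1$.
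\end{lemma}

A \emph{list} is a finite sequence $(U_j,d_j)$ of regions and estimators whose last region is $\Z$. It defines the estimator $\td(z)=d_j(z)$, where $j$ is the first index with $z\in U_j$. Regions are always understood to be intersected with $\Z$.

We call $U$ \emph{rigid for $\td$ given $\cE$} if every estimator that has risk nowhere larger than that of $\td$, and equals $\td$ a.e.\ on $\cE$, also equals $\td$ a.e.\ on $U$. By induction, a list estimator is admissible if each region is rigid given the union of its predecessors. Throughout, $\td$ satisfies $\|\td\|\le C(1+\|x\|)$, where $C$ denotes a constant that may change from line to line.

\begin{lemma}\label{lem.half}
Let $U=\{q(z,\theta)<c\}$, where $c\le\infty$. If $\td=\theta$ on $U\setminus\cE$, then $U$ is rigid given $\cE$.
\end{lemma}

Curved regions require coordinates near a regular point $z_0$. Let $A=\{\theta:\nu_\theta\in\Xi\}$, an affine space of dimension $\dim\Xi-1$. For $u\in\Xi$ write $\nabla V(u)=\kappa(u)\nu_{d(u)}$, so that $\delta(z)=d(\Pi z)$. If the differential of $u\mapsto(d(u),V(u))$ annihilates $e$, then $\nabla V\cdot e=0$ and $V''e$ is parallel to $\nabla V$. Hence $V''(e,e)=0$ and $e=0$. Therefore $(\theta,c)=(d(u),V(u))\in A\times\R$ are local coordinates on $\Xi$, with inverse $u(\theta,c)$.

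A \emph{chart} is a neighbourhood $O+O^\perp$ of $z_0$, where $O^\perp$ is an open ball in $\Xi^\perp$ and $O$ is the product of an open ball and an open interval in these coordinates. We take it so small that \eqref{regular} holds on it and that $O$ lies in the ball $O_0$ of Lemma \ref{lem.saddle}. We call $V(\Pi z)$ the \emph{level} of $z$, and the level sets within a chart \emph{plaques}. A \emph{box} is a set $T\times I\subset O$, with $T$ a closed cube in $A$ and $I$ a closed interval, both with nonempty interior. Put
\[
H(\theta,c)=\{z:\nu_\theta\cdot(z-u(\theta,c))<0\},
\]
so that $H(z)=H(\theta,c)$ for points of the chart with $\Pi z=u(\theta,c)$.

\begin{lemma}\label{lem.chart}
In a chart the following hold.
\begin{enumerate}
\item[(a)] $\overline{H(\theta,c)}\subset H(\theta,c')$ for $c<c'$.
\item[(b)] $u(\theta,c)\notin\overline{H(\theta',c)}$ for $\theta'\ne\theta$.
\item[(c)] If $z\in\partial H(\theta,c)$ and $\Pi z\ne u(\theta,c)$, then $z\in H(\theta',c)$ for some $\theta'$ arbitrarily close to $\theta$.
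\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem.layer}
Let $T\times I$ be a box, $c\in I$ and $U=\bigcup_{\theta\in T}H(\theta,c)$. Suppose that $\Pi(U\setminus\cE)$ lies in a compact subset of the interior of the box, and that $\td(z)=d(\Pi z)$ on $U\setminus\cE$. Then $U$ is rigid given $\cE$.
\end{lemma}

Acyclicity lets us put regions from different charts in a consistent order. For plaques $P,P'$ write $P\succ P'$ if some chain of regular points starts in $P$ and ends in $P'$.

\begin{lemma}\label{lem.order}
Let $\delta$ be acyclic, and let $z,z'$ be regular points with $H(z)=H(z')$.
\begin{enumerate}
\item[(a)] The relation $\succ$ is a strict partial order. Within a chart, $P\succ P'$ if $P$ has the higher level.
\item[(b)] If $z$ lies in a chart with projection $\Pi$, then $\Pi z'=\Pi z$.
\item[(c)] If $z_0$ is regular, $z\in\overline{H(z_0)}$ and $H(z_0)\ne H(z)$, then there is a chain of regular points from $z_0$ to $z'$.
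\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{thm.closure}}
An admissible estimator has finite risk at some $\omega_0$, since otherwise a constant dominates it. By Lemma \ref{lem.stein} it is a limit in probability of Bayes estimators for finitely supported priors. Passing to a diagonal subsequence shows that (ii) implies (iii).

For such a Bayes estimator and $z'\in H(z)$, convexity gives
\[
M_G(z')\ge M_G(z)+\nabla M_G(z)\cdot(z'-z)>M_G(z),
\]
so there is no cycle. Cycles are defined by finitely many strict inequalities, so acyclicity is preserved by a.e.\ limits. Thus (iii) implies (i).

Assume (i), and let $\Z_0$ be a set of full measure without cycles. Choose $z_1,z_2,\ldots\in\Z_0$ so that the pairs $(z_i,\delta(z_i))$ are dense in the graph of $\delta$ over $\Z_0$. For each $k$ we can order $z_1,\dots,z_k$ so that $z_j$ precedes $z_i$ whenever $z_j\in H(z_i)$. List the pairs $(H(z_i),\delta(z_i))$ in this order, followed by $(\Z,0)$. The resulting estimator $\td_k$ is admissible by Lemma \ref{lem.half}.

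We show that $\td_k(z)\to\delta(z)$ at every point $z$ of approximate continuity of $\delta$, and hence a.e. Let $v_0$ be the unit vector in the direction of $\nu_{\delta(z)}$. For any other unit vector $v$, the vector $e=v_0-v$ satisfies $v_0\cdot e>0>v\cdot e$. By approximate continuity there are points $z'\in\Z_0$ for which the direction of $z'-z$ is arbitrarily close to that of $e$ and $\delta(z')$ is arbitrarily close to $\delta(z)$. By density, some $z_j$ therefore satisfies
\begin{equation}\label{wedge}
z\in H(z_j),\qquad v\cdot(z_j-z)<0.
\end{equation}
Given $\epsilon\in(0,1)$, compactness shows that finitely many indices $j$ serve for all $v$ with $\|v-v_0\|\ge\epsilon$.

Let $k$ exceed these indices, let $H(z_i)$ be the first region containing $z$, and let $v$ be the unit vector in the direction of $\nu_{\delta(z_i)}$. If $\|v-v_0\|\ge\epsilon$, then \eqref{wedge} gives $z_j\in H(z_i)$. So $H(z_j)$ is an earlier region containing $z$, a contradiction. Hence $\|v-v_0\|<\epsilon$, and (ii) follows.

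The last assertion holds because the admissible estimators form a complete class and belong to every complete class. \qed

\subsection{Proof of Theorem \ref{thm.match}}\label{sec.construct}
The ``if'' part follows from Theorem \ref{thm.closure}. For the converse, fix an open set $\Omega$ with compact closure in $\Z$, and $\epsilon>0$. We construct a finite sequence of pairs $(U_j,d_j)$ with three properties.
\begin{enumerate}
\item[(L1)] Each region is a union of half-spaces $H(z)$ with $z\in\Omega$, and the values assigned lie in a compact subset of $\delta(\Omega)$.
\item[(L2)] Each pair satisfies the hypothesis of Lemma \ref{lem.half} or Lemma \ref{lem.layer}, with $\cE$ the union of the earlier regions.
\item[(L3)] Outside a set of measure less than $\epsilon$, each $z\in\Omega$ lies in some region and is assigned the value $\delta(z)$.
\end{enumerate}
Appending $(\Z,0)$ then gives an admissible estimator. This proves the theorem, because $\{P_\omega:\omega\in\cP\}$ is tight in $\Z$ and has uniformly bounded densities on $\Omega$.

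\smallskip\noindent[\textbf{Choice of boxes}]
Cover all but measure $\epsilon/2$ of $\Omega$ by finitely many charts contained in $\Omega$. Assign each covered point $z$ to the first chart $i$ for which $H(z)$ has the form $H_i(\theta,c)$. By Lemma \ref{lem.order}(b), $\Pi_iz=u_i(\theta,c)$. Replace each of the resulting classes by a compact subset, losing arbitrarily little measure.

The half-spaces arising from different classes then form disjoint compact sets, when $\{\nu_\theta\cdot z<b\}$ is identified with $(\theta,b)$. Cover the projection of each class by the cells of a grid in the coordinates $(\theta,c)$, so fine that the cells lie in their chart and cells from different charts have no half-space in common. Shrink the cells slightly, and discard the points that project near the grid faces. This again loses arbitrarily little measure.

After renumbering we have boxes $T_i\times I_i$, no two of which have a half-space in common, smaller boxes $T_i'\times[c_i',c_i'']$ in their interiors, and compact sets $K_i\subset\Omega$ of regular points. The set $\Omega\setminus\bigcup K_i$ has measure less than $\epsilon$. For $z\in K_i$ we have $\Pi_iz=u_i(\theta,c)$ and $H(z)=H_i(\theta,c)$, with $(\theta,c)$ in the interior of the smaller box.

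\smallskip\noindent[\textbf{The list}]
Let $\alpha>0$ be small. For each $i$ and each $c\in\{c_i',c_i'+\alpha,c_i'+2\alpha,\dots\}$ with $c\le c_i''$ we define a step $(i,c)$. Put $W=T_i$ if $c=c_i'$, and $W=T_i\setminus\operatorname{int}T_i'$ otherwise. The step has two parts.
\begin{enumerate}
\item List finitely many pairs $(H_i(\theta,c+\alpha),\theta)$, $\theta\in W$, whose regions cover $\Z\cap\bigcup_{\theta\in W}H_i(\theta,c)$. This is possible by Lemma \ref{lem.chart}(a) and compactness.
\item List the region $\bigcup_{\theta\in T_i}H_i(\theta,c)$ with the estimator $d_i(\Pi_iz)$ of the chart.
\end{enumerate}
Each step corresponds to the plaque at level $c$ in its chart. By Lemma \ref{lem.order}(a) we can order the steps so that one with plaque $P'$ comes before one with plaque $P$ whenever $P\succ P'$.

Let $z$ first appear in the second part of step $(i,c)$. The continuous function
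\[
b\longmapsto\min_{\theta\in T_i}\nu_\theta\cdot(z-u_i(\theta,b))
\]
is negative at $b=c$. It is nonnegative at $b=c_i'$, because of the first part of step $(i,c_i')$. So it vanishes at some $c^*\in[c_i',c)$, with minimizer $\theta^*$. Then $z\in\partial H_i(\theta^*,c^*)\subset H_i(\theta^*,c)$. Since $z$ has not appeared earlier, $\theta^*\in\operatorname{int}T_i'$. Lemma \ref{lem.chart}(c) and minimality now give $\Pi_iz=u_i(\theta^*,c^*)$, a point of the smaller box. Thus the assigned value is well defined, and (L1) and (L2) hold.

\smallskip\noindent[\textbf{Agreement with $\delta$}]
Let $z\in K_j$, and let $c(z)$ be the first level in the grid for box $j$ that exceeds $V_j(\Pi_jz)$. The second part of step $(j,c(z))$ contains $z$ and has the value $\delta(z)$. For small $\alpha$, no earlier region from box $j$ contains $z$. This holds uniformly on $K_j$, by Lemma \ref{lem.chart}(a),(b) and compactness.

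Suppose that, along a sequence $\alpha_m\to0$, some $z_m\in K_j$ lies in an earlier region from another box $i$. Then $z_m\in H_i(\theta_m,c_m+\alpha_m)$, where step $(i,c_m)$ precedes step $(j,c(z_m))$. Along a subsequence $z_m\to z\in K_j$ and $(\theta_m,c_m)\to(\theta,c)$, so that $z\in\overline{H_i(\theta,c)}$.

Choose $z_0$ in the chart of box $i$ with $H(z_0)=H_i(\theta,c)$, and $z'$ in the chart of box $j$ with $H(z')=H(z)$. These two half-spaces differ, so Lemma \ref{lem.order}(c) gives a chain from $z_0$ to $z'$. It remains a chain when its endpoints are moved slightly. For large $m$ the plaques $P$ of $(i,c_m)$ and $P'$ of $(j,c(z_m))$ therefore satisfy $P\succ P'$, which contradicts the order of the steps. Hence (L3) holds for small $\alpha$. \qed

\section{Minimaxity}\label{sec.mini}
In this section $p\ge3$, $r=\|x\|^2$, $w=r/s$, and $a_*,a_\pm$ are given by \eqref{aaa}. An estimator is minimax if and only if its risk never exceeds $p$. Our building blocks are the simple estimators of Maruyama and Strawderman (2005, 2021),
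\begin{equation}
\delta_a=(1-B_a)x,\qquad B_a=\frac{a}{w+1+a}=\frac{as}{t+as}.
\end{equation}

\begin{thm}\label{thm.explicit}
Let $a_1,\dots,a_J$ be a monotone sequence in $[a_-,a_+]$, let $c_1,\dots,c_{J-1}\in(0,\infty)$, and let $c_J=\infty$. The estimator given by the list $(\{st^{a_j}<c_j\},\delta_{a_j})_{j\le J}$ is admissible and minimax. In particular, so is \eqref{example}.
\end{thm}

These estimators are still piecewise generalized Bayes. That property is not necessary either.

\begin{thm}\label{thm.nowhere}
There is an admissible minimax estimator that does not agree a.e.\ with a generalized Bayes estimator on any nonempty open set.
\end{thm}

The last result concerns the estimators $\delta_\phi=(1-\phi(w)/w)x$ of Baranchik (1970).

\begin{thm}\label{thm.js}
Let $\phi$ be nonnegative, nondecreasing, and analytic except at finitely many points, with $0<\sup\phi<2a_*$. Let $\phi(w)/w$ be nonincreasing and at most $1$. For every compact set $\cP$ of parameters and every $\epsilon>0$ there is an admissible minimax estimator $\td$ such that
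\[
P_\omega(\td\ne\delta_\phi)<\epsilon\quad\text{and}\quad|R(\omega,\td)-R(\omega,\delta_\phi)|<\epsilon\qquad\text{for all }\omega\in\cP.
\]
This applies to the positive-part James--Stein estimator, for which $\phi(w)=\min(w,a_*)$.
\end{thm}

Two lemmas give Theorem \ref{thm.explicit}. The first rests on the fact that $\delta_a$ is generalized Bayes for a whole family of priors, which can be pushed towards $\eta=\infty$.

\begin{lemma}\label{lem.a}
Suppose that $\|\td-x\|\le C\|x\|s/t$ a.e.\ outside a compact subset of $\Z$. Let $a>a_*$ and $U=\{st^a<c\}$, where $c\le\infty$. If $\td=\delta_a$ on $U\setminus\cE$, then $U$ is rigid given $\cE$.
\end{lemma}

\begin{lemma}\label{lem.risk}
The estimators of Theorem \ref{thm.explicit} have risk at most $p-\frac14(p-2)E_\omega[B_{a_-}]$.
\end{lemma}

For Theorem \ref{thm.js} we pass slowly from $\delta_\phi$ to $\delta_{a_+}$. With $\psi(y)=\min\{1,(2-|y|)_+\}$ and $L>0$, put
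\begin{equation}\label{interp}
\chi=\psi\Bigl(\frac{\log t}{L}\Bigr)\psi\Bigl(\frac{\log(t/s)}{L}\Bigr),\qquad
\delta^\circ=(1-\chi)\delta_{a_+}+\chi\delta_\phi.
\end{equation}
The function $\chi$ has compact support in $\Z$. Choose $c_0>0$ so small that the closure of $U_0=\{st^{a_-}<c_0\}$ misses this support. Let $\delta^*$ equal $\delta_{a_-}$ on $U_0$ and $\delta^\circ$ elsewhere.

\begin{lemma}\label{lem.interp}
For all large $L$ the following hold.
\begin{enumerate}
\item[(a)] $\delta^\circ$ is acyclic and regular a.e.
\item[(b)] There is an open set $\Omega\supset\operatorname{supp}\chi$, disjoint from $U_0$ and with compact closure in $\Z$, such that the half-spaces of $\delta^\circ$ satisfy $H(z)\cap\Z\subset\Omega\cup\overline{U_0}$ for all $z\in\Omega$.
\item[(c)] For some $\kappa>0$, $R(\omega,\delta^*)\le p-\kappa E_\omega[s/t]$ for all $\omega$.
\end{enumerate}
\end{lemma}

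\begin{lemma}\label{lem.slack}
For each compact $K\subset\Z$ there is a constant $C$ such that
\[
\eta(1+\|\theta\|)\sup_{z\in K}f(z\mid\omega)\le CE_\omega[s/t]\qquad\text{for all }\omega.
\]
\end{lemma}

\subsection{Proofs of Theorems \ref{thm.explicit} and \ref{thm.nowhere}}
Theorem \ref{thm.explicit} follows from Lemma \ref{lem.a}, applied to each region in turn, and Lemma \ref{lem.risk}.

For Theorem \ref{thm.nowhere}, let $\mathcal M$ consist of the estimators of Theorem \ref{thm.explicit} with $a_+>a_1>\dots>a_J>a_-$. Fix $\omega_0$ and let $\overline{\mathcal M}$ be the closure of $\mathcal M$ in $L^2(P_{\omega_0})$. Its elements satisfy $\|\delta\|\le\|x\|$. By dominated convergence, $R(\omega,\cdot)$ and $\Delta(G,\cdot)$ are continuous on $\overline{\mathcal M}$ for each $\omega$ and each finitely supported $G$. So all elements are minimax. By Lemma \ref{lem.stein}, the sets $\{\delta:\inf_G\Delta(G,\delta)<1/k\}$ are open and contain $\mathcal M$, and their intersection consists of admissible estimators.

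For a rational open ball $O\subset\Z$ and an integer $m$, let $\mathcal L_{O,m}$ be the set of elements that agree a.e.\ on $O$ with an $m$-Lipschitz function. It is closed by the Arzel\`a--Ascoli theorem. We show that its complement is dense.

Given $\delta\in\mathcal M$, choose $z_0\in O$ with $x_0\ne0$ that lies on the boundary of no region. Let $j$ index the first region containing it. Insert the pair $(\{st^a<s_0t_0^a\},\delta_a)$ just before the $j$th pair, with $a$ slightly larger than $a_j$. The new estimator belongs to $\mathcal M$ and jumps across a hypersurface through $z_0$, so it is not in $\mathcal L_{O,m}$. It tends to $\delta$ a.e., and hence in $L^2(P_{\omega_0})$, as $a\downarrow a_j$.

By Baire's theorem some admissible element of $\overline{\mathcal M}$ lies in no $\mathcal L_{O,m}$. A generalized Bayes estimator is a ratio of Laplace transforms, so it is locally Lipschitz on any open set where it is defined a.e. The theorem follows. \qed

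\subsection{Proof of Theorem \ref{thm.js}}
As $L\to\infty$, the set $\{\chi=1\}$ increases to $\Z$. On this set $\delta^*=\delta_\phi$, and both estimators are bounded in norm by $\|x\|$. So we may fix $L$ such that Lemma \ref{lem.interp} applies and $\delta^*$ satisfies the two inequalities of the theorem with $\epsilon/2$.

Apply the construction of Section \ref{sec.construct} to $\delta^\circ$ and the set $\Omega$ of Lemma \ref{lem.interp}, with exceptional measure $\epsilon'$. Put $(U_0,\delta_{a_-})$ in front of the resulting sequence and $(\Z,\delta_{a_+})$ at the end. Let $\td$ be the estimator of this list.

By (L1) and Lemma \ref{lem.interp}(b), $\td=\delta^*$ a.e.\ outside $\Omega$. The first and last regions are therefore rigid by Lemma \ref{lem.a}. The others are rigid by (L2), which remains true when $\cE$ is enlarged. So $\td$ is admissible.

On $\Omega$ both $\td$ and $\delta^*$ are bounded by $\sup_\Omega\|x\|$, and by (L3) they differ on a set of measure less than $\epsilon'$. Lemma \ref{lem.slack} gives
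\[
|R(\omega,\td)-R(\omega,\delta^*)|\le C\epsilon'\eta(1+\|\theta\|)\sup_{z\in\Omega}f(z\mid\omega)\le C\epsilon'E_\omega[s/t],
\]
where $C$ depends on neither $\omega$ nor $\epsilon'$. For small $\epsilon'$, Lemma \ref{lem.interp}(c) shows that $\td$ is minimax, and the two inequalities of the theorem hold. \qed

\section{Concluding remarks}\label{sec.cr}
With known variance, admissibility forces an estimator to be an analytic posterior mean. With unknown variance, acyclicity is the strongest necessary condition that is stable under limits. Consequently no criterion that requires an estimator to be generalized Bayes can describe all admissible estimators, or even all admissible minimax estimators. Lack of smoothness is not in itself a proof of inadmissibility in this model.

Our results describe the closure of the admissible class, and do not decide whether a given acyclic estimator is itself admissible. For example, $X$ is acyclic for every $p$. Theorem \ref{thm.js} does not assert that $\td$ dominates $\delta_\phi$. Finally, our constructions use a fixed unit of measurement, so they do not address whether admissible estimators that are scale equivariant must be generalized Bayes.

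\appendix
\section{Proofs of lemmas in Section \ref{sec.adm}}

\subsection{Proof of Lemma \ref{lem.pen}}
Put $g(z,\theta)=F(q(z,\theta),\theta)$ and $V(z)=\min_\theta g(z,\theta)$. If $z'\in H(z)$, then $V(z')\le g(z',\delta(z))<V(z)$. So there is no cycle.

Under the further assumptions $V$ is semialgebraic. Semialgebraic functions are analytic off a closed null set, and semialgebraic sets have null boundaries (Bochnak, Coste and Roy, 1998). Where $V$ is differentiable, every minimizer $\theta$ satisfies $\nabla V=(\partial_1F)\nu_\theta$, which determines $\theta$. Hence almost every point has a neighbourhood on which $V$ and $\delta$ are analytic and $\delta$ takes values in a single $\Theta_j$. Let $\Xi$ be the span of $\{\nu_\theta:\theta\in\Theta_j\}$. Since $\nabla V\in\Xi$, the function $V$ depends locally only on $\Pi z$.

Let $e\in\Xi\setminus\{0\}$ be orthogonal to $\nabla V(z)$, and take $\theta$-derivatives along $\Theta_j$. At $(z,\delta(z))$ we have $g_{zz}(e,e)=0$. Also $b=g_{\theta z}e\ne0$, since otherwise $e$ would be orthogonal to $\nu_\theta$ for all $\theta\in\Theta_j$. Let $\dot\delta$ be the derivative of $\delta$ in the direction $e$. Differentiating $g_\theta(z,\delta(z))=0$ gives $g_{\theta\theta}\dot\delta=-b\ne0$. As $g_{\theta\theta}$ is nonnegative definite,
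\[
V''(e,e)=b\cdot\dot\delta=-g_{\theta\theta}(\dot\delta,\dot\delta)<0.
\]
Thus $\delta$ is regular at $z$.

\subsection{Proof of Lemma \ref{lem.stein}}
Each $R(\omega,\cdot)$ is convex and, by Fatou's lemma, lower semicontinuous on $L^2(P_{\omega_0})$. So it is weakly lower semicontinuous. The sublevel sets of $R(\omega_0,\cdot)$ are weakly compact.

If $R(\omega_0,\delta)<\infty$, then $R(\omega_0,\cdot)$ attains its minimum among the estimators that are at least as good as $\delta$. The minimizer is unique by strict convexity, and hence admissible. An estimator whose risk is everywhere infinite is dominated by the admissible estimator $0$. This proves completeness.

If $\delta'$ is at least as good as $\delta$, then $\Delta(G,\delta')\le\Delta(G,\delta)$, and so $\eta_0E_{\omega_0}\|\delta'-\delta\|^2\le4\Delta(G,\delta)$. This proves sufficiency.

Conversely, let $\delta$ be admissible and $\epsilon>0$. By weak compactness there are points $\omega_1,\dots,\omega_k$ at which $\delta$ has finite risk, and $\epsilon'>0$, such that no $\delta'$ satisfies both
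\[
R(\omega_0,\delta')\le R(\omega_0,\delta)-\epsilon\quad\text{and}\quad R(\omega_i,\delta')\le R(\omega_i,\delta)+\epsilon'\quad(1\le i\le k).
\]
Separation in $\R^{k+1}$ gives $g_0,\dots,g_k\ge0$, not all zero, with
\[
\sum_{i=0}^kg_i\{R(\omega_i,\delta')-R(\omega_i,\delta)\}\ge-g_0\epsilon+\epsilon'\sum_{i=1}^kg_i
\]
whenever these risks are finite. Taking $\delta'=\delta$ shows that $g_0>0$, so we may assume $g_0=1$. Let $G$ put mass $g_i$ at $\omega_i$. Taking $\delta'=\delta_G$ gives $\Delta(G,\delta)\le\epsilon$.

\subsection{Proof of Lemma \ref{lem.half}}
For finite $c$, apply Lemma \ref{lem.mix} to the single pair $\ell=q(\cdot,\theta)$, $d=\theta$. The case $c=\infty$ follows by letting $c$ increase.

\subsection{Proof of Lemma \ref{lem.chart}}
Parts (a) and (b) follow from the inequality $V(u')-V(u)<\nabla V(u)\cdot(u'-u)$ for $u'\ne u$.

For (c), put $u=u(\theta,c)$ and $e=\Pi z-u$. Then $e\ne0$ and $\nabla V(u)\cdot e=0$. Take a curve $u_\epsilon$ in $\{V=c\}$ that starts at $u$ with velocity $e$. The function $\nabla V(u_\epsilon)\cdot(z-u_\epsilon)$ vanishes at $\epsilon=0$ and has derivative $V''(e,e)<0$ there. So $z\in H(d(u_\epsilon),c)$ for small $\epsilon>0$.

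\subsection{Proof of Lemma \ref{lem.layer}}
Let $Q\subset\Xi$ be the box. For $u\in Q$ put
\[
\ell_u(z)=V(u)+\nabla V(u)\cdot(z-u),\qquad d_u=d(u),\qquad h=\min_{u\in Q}\ell_u.
\]
Since $\ell_u$ is $\kappa(u)q(z,d(u))$ plus a constant, these are normal pairs in the sense of Appendix \ref{app.pre}.

If $d(u)=\theta$, concavity gives $\ell_u(u(\theta,c))\ge c$. Hence $\{\ell_u<c\}\subset H(\theta,c)$, with equality when $V(u)=c$. Therefore $U=\{h<c\}$, a bounded subset of $\Z$. The function $h$ is bounded below on $\Z$ and strictly increasing in $t$.

Let $\mu$ be Lebesgue measure on $Q$, and let $\mathrm d\mu_\lambda=\kappa b_\lambda\rd\mu$, with $b_\lambda$ from Lemma \ref{lem.saddle}. Condition \eqref{finite} holds because $Q$ is compact and $\td$ has linear growth. In the notation of Lemma \ref{lem.mix},
\[
\int_Q\nabla V(u)e^{-\lambda\ell_u}b_\lambda(u)\rd u=m_\lambda\,\nu_{\bar d_\lambda}.
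\]
So Lemma \ref{lem.saddle} gives $\rho>0$ with $\|\td-\bar d_\lambda\|\le Ce^{-\rho\lambda}$ on $U\setminus\cE$.

Let $c'\le c$. On $\{c'-\rho\le h<c'\}\setminus\cE$ we then have
\[
e^{\lambda c'}\|\td-\bar d_\lambda\|^2m_\lambda\le Ce^{-2\rho\lambda}e^{\rho\lambda}\to0.
\]
By Lemma \ref{lem.mix}, $\{h<c'\}$ is rigid given $\cE\cup\{h<c'-\rho\}$. Apply this with $c'=c-m\rho,\dots,c-\rho,c$, where $m$ is so large that the first of these regions is empty.

\subsection{Proof of Lemma \ref{lem.order}}
The regular points form an open set on which $\delta$ is continuous. A cycle of regular points would persist under small perturbations of all its points, so there is none.

[Part (a)] Take two points of a chart, the second at a lower level, and join them by a segment in the chart coordinates. Along this curve $\nu_{\delta(z)}\cdot\dot z<0$, so a fine subdivision is a chain. This proves the second assertion.

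Now let a chain end in a plaque $P'$. Its last point can be moved to a slightly higher level, and the chain can then be continued to any prescribed point of $P'$. Hence $\succ$ is transitive, and $P\succ P$ would produce a cycle.

[Part (b)] Suppose $\Pi z'\ne\Pi z$. Since $z'\in\partial H(z)$, Lemma \ref{lem.chart}(c) gives $z_1$ in the plaque of $z$ with $z'\in H(z_1)$. By Lemma \ref{lem.chart}(a), applied in a chart at $z'$, there is $z_2$ arbitrarily near $z'$ with $H(z_2)\supset\overline{H(z')}\ni z$. The chain $z_1,z_2,z$ starts and ends in the same plaque, contrary to (a).

[Part (c)] The plaque through $z$ meets $H(z_0)$. Indeed, either $z\in H(z_0)$, or the plaque crosses $\partial H(z_0)$ transversally at $z$. As $H(z_0)$ is open, it contains a point $z_1$ of the chart of $z$ at a higher level than $z$. Choose $z_2$ in this chart with the same $\theta$-coordinate as $z$ and an intermediate level. There is a chain from $z_1$ to $z_2$, and $z'\in\overline{H(z)}\subset H(z_2)$. So $z_0,z_1,\dots,z_2,z'$ is a chain.

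\section{Proofs of lemmas in Section \ref{sec.mini}}

\subsection{Proof of Lemma \ref{lem.a}}
It suffices to treat finite $c$. For $u\in\R$ put
\[
\kappa_u=e^{-au}+e^u,\qquad \ell_u=e^{-au}s+e^ut=\kappa_us+e^ur,\qquad d_u=(1-e^u/\kappa_u)x.
\]
These are normal pairs. Take $\mathrm d\mu_\lambda=\mathrm d\mu=\kappa_u\rd u$ in Lemma \ref{lem.mix}. The function $h=\min_u\ell_u$ is a constant multiple of $(st^a)^{1/(1+a)}$, so $U$ is a sublevel set of $h$.

Let $I_1=\int e^{-au}e^{-\lambda\ell_u}\rd u$ and $I_2=\int e^ue^{-\lambda\ell_u}\rd u$. The identity $\int\partial_ue^{-\lambda\ell_u}\rd u=0$ says that $asI_1=tI_2$. Hence, for every $\lambda$,
\[
\bar d_\lambda=\Bigl(1-\frac{I_2}{I_1+I_2}\Bigr)x=\delta_a.
\]
It remains to check \eqref{finite}. Integrating first over $x$ and $s$ gives
\begin{equation}\label{regret}
\iint\|d_u-x\|^2e^{-\ell_u}s^{n/2-1}\rd z\rd\mu=C\int_{\R}e^{(1-p/2)u}\kappa_u^{-n/2-1}\rd u,
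\end{equation}
which is finite because $a(n+2)>p-2$. Outside a compact set, the hypothesis and Jensen's inequality give
\[
\|\td-x\|^2m_1\le C\|\delta_a-x\|^2m_1\le C\int\|d_u-x\|^2e^{-\ell_u}\rd\mu.
\]
On the compact set the left side is bounded. Together with \eqref{regret}, this proves \eqref{finite}.

\subsection{Proof of Lemma \ref{lem.risk}}\label{app.risk}
Here and in the next proof, partial derivatives are taken in the variables $(x,s)$ or $(r,s)$. For an estimator $x+\gamma$ with $\gamma=-B(r,s)x$, the usual unbiased estimate of $R-p$ (Efron and Morris, 1976; Stein, 1981) is
\[
\hat R=(n-2)\|\gamma\|^2/s+2\partial_s\|\gamma\|^2+2\operatorname{div}_x\gamma.
\]
With $D=\partial_r-B\partial_s$ and $\Phi=wB$, this becomes
\begin{equation}\label{sure}
\hat R=B\{(n+2)\Phi-2(p-2)\}-4sD\Phi.
\end{equation}
We have $Dw=(1+\Phi)/s>0$. For $B=B_a$ the function $\Phi$ is increasing in $w$ and at most $a$. So
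\begin{equation}\label{surea}
\hat R\le-\tfrac13(p-2)B_{a_-}\qquad\text{for }a\in[a_-,a_+].
\end{equation}

Jumps add surface terms. The difference of losses $\Lambda=\eta\|\gamma\|^2+2\eta\gamma\cdot(x-\theta)$ satisfies
\[
(\Lambda-\hat R)f=-2\partial_s(\|\gamma\|^2f)-2\operatorname{div}_x(\gamma f).
\]
Integrating below a locally Lipschitz graph $s=y(x)$ gives
\begin{equation}\label{surface}
\int_{s<y(x)}(\Lambda-\hat R)f\rd z=\int\bigl[(2\gamma\cdot\nabla y-2\|\gamma\|^2)f\bigr]_{s=y(x)}\rd x,
\end{equation}
and the integral over all of $\Z$ is zero. For the functions used here, $\gamma$ is locally Lipschitz, the three terms of $\hat R$ are bounded, and $\|\gamma\|^2f=O(s^{n/2+1})$ as $s\to0$. So there are no other boundary terms.

Write the $j$th region of the list as $\{s<y_j(x)\}$, and put $\gamma_j=-B_{a_j}x$. Since $D(st^a)=0$ when $B=B_a$, we have $\nabla y_j=2\gamma_j$. The estimator $\delta_{a_j}$ is used between the graphs of $\max_{i<j}y_i$ and $\max_{i\le j}y_i$. Apply \eqref{surface} to these graphs and add. For almost every $x$, each change from $\delta_{a_i}$ to $\delta_{a_j}$ as $s$ increases occurs at $s=y_i(x)$, and contributes
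\[
\{(4\gamma_i\cdot\gamma_i-2\|\gamma_i\|^2)-(4\gamma_j\cdot\gamma_i-2\|\gamma_j\|^2)\}f=2\|\gamma_j-\gamma_i\|^2f.
\]
Thus $R-p$ is $E_\omega[\hat R]$ plus the integral over $x$ of these contributions.

From $0\le\partial_aB_a\le B_{a_-}/a_-$ and $wB_{a_-}\le a_-$ we get
\[
\|\gamma_j-\gamma_i\|^2\le(a_j-a_i)^2sB_{a_-}/a_-.
\]
Both $B_{a_-}/s$ and $e^{-\eta s/2}$ decrease in $s$, so
\[
\int_0^yB_{a_-}f\rd s\ge\frac2{n+2}\bigl[sB_{a_-}f\bigr]_{s=y}.
\]
Each contribution is therefore at most
\begin{equation}\label{jump}
\frac{(n+2)(a_j-a_i)^2}{a_-}\int_0^{y_i(x)}B_{a_-}f\rd s.
\end{equation}
By monotonicity, the squares $(a_j-a_i)^2$ for a given $x$ sum to at most $(a_+-a_-)^2$. Also $(n+2)(a_+-a_-)^2/a_-=(p-2)/12$. Combining this with \eqref{surea} proves the lemma.

\subsection{Proof of Lemma \ref{lem.interp}}
Write $\delta^\circ=(1-B)x$, where $B=(1-\chi)B_{a_+}+\chi B_\phi$ and $B_\phi=\phi(w)/w$. The two monotonicity assumptions show that $B_\phi$ extends continuously to $w=0$ and is locally Lipschitz for $w>0$, with $-B_\phi/w\le B_\phi'\le0$. They also give
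\begin{equation}\label{Bbound}
C^{-1}s/t\le B\le\min(1,Cs/t).
\end{equation}
In this proof $C$ does not depend on $L$.

We have $D\log t=(1-B)/t$ and $D\log(t/s)=(1-B)/t+B/s$. The second factor of $\chi$ varies only where $t/s\ge e^L$, and there $B\le1/2$ for large $L$. Hence
\[
|D\chi|\le C(1-B)/(Lt).
\]
Since $Dw>0$, the monotonicity assumptions now give
\begin{equation}\label{DB}
DB\le C(1-B)/(Lt),\qquad D\Phi\ge-C/(Lt).
\end{equation}

[Part (a)] Consider the equation $y'(r)=-B(r,y(r))$. Its right side is bounded, continuous, and locally Lipschitz in $y$, and \eqref{Bbound} keeps solutions positive. So each point $(r,s)$ lies on a unique solution defined on $[0,\infty)$. Let $v(z)$ be the value at $r=0$ of the solution through $z$. The function $v$ is continuous, and strictly increasing in $s$.

A level set of $v$ is the graph $t=y(\|x\|^2)+\|x\|^2$, whose gradient is $2\delta^\circ$. As $D$ is the derivative along solutions, its radial derivatives are $2(1-B)\|x\|\ge0$ and
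\begin{equation}\label{convex}
2(1-B-2rDB)\ge1-B,
\end{equation}
by \eqref{DB} for large $L$. So the graph is convex, and $H(z)$ is the open half-space below its tangent plane at $z$. Thus $v<v(z)$ on $H(z)\cap\Z$, and $\delta^\circ$ is acyclic.

Almost every point has a neighbourhood on which $B$ is analytic and either $B\equiv1$ or $B<1$. In the first case $\delta^\circ=0$, which is regular with $\Xi$ the $t$-axis. In the second case the differential equation has a local analytic first integral $V$ with $\partial_sV>0$. Its level sets are graphs with positive definite Hessian, by \eqref{convex}. So $V''$ is negative definite on their tangent spaces, and $\delta^\circ$ is regular with $\Xi=\R^{p+1}$.

[Part (b)] Choose $v_0$ with $\operatorname{supp}\chi\subset\{v<v_0\}$, and put $\Omega=\{v<v_0\}\setminus\overline{U_0}$. Only compactness remains to be checked. For large $r$ the curve $v=v_0$ lies where $\chi=0$, so $st^{a_+}$ is constant on it and $st^{a_-}\to0$. Hence $r$ is bounded on $\Omega$. Also $s\le v_0$ and $st^{a_-}\ge c_0$ there, so $s$ is bounded away from $0$ and $\infty$.

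[Part (c)] We have $\Phi\le\max(a_+,\sup\phi)<2a_*$. By \eqref{sure}, \eqref{Bbound} and \eqref{DB}, for large $L$ the risk estimate of $\delta^\circ$ is at most $-\kappa s/t$ for some $\kappa>0$. The only jump of $\delta^*$ is from $\delta_{a_-}$ to $\delta_{a_+}$ across $\partial U_0$. By \eqref{jump} it contributes at most $\frac1{12}(p-2)E_\omega[B_{a_-}1_{U_0}]$. Together with \eqref{surea} on $U_0$, this proves (c), after decreasing $\kappa$ if necessary.

\subsection{Proof of Lemma \ref{lem.slack}}
Put $\xi=-\eta\nu_\theta/2$. Then $f=c(\omega)s^{n/2-1}e^{\xi\cdot z}$ and $\eta(1+\|\theta\|)\le3\|\xi\|$. Choose $\rho>0$ so that the closed $3\rho$-neighbourhood $K'$ of $K$ lies in $\Z$, and let $z^*$ maximize $\xi\cdot z$ on $K$. On the ball of radius $\rho$ about $z^*+2\rho\xi/\|\xi\|$ we have
\[
e^{\xi\cdot z}\ge e^{\rho\|\xi\|}e^{\xi\cdot z^*}\ge\rho\|\xi\|e^{\xi\cdot z^*}.
\]
This ball lies in $K'$, where $s$ and $t$ are bounded away from $0$ and $\infty$. Integrating $(s/t)f$ over it gives the result.

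\section{Preliminary results}\label{app.pre}
We call $(\ell,d)$ a \emph{normal pair} if
\[
\ell(z)=\kappa\{s+\tau\|x-\vartheta\|^2\}+\text{const},\qquad d(z)=x-\tau(x-\vartheta)
\]
for some $\kappa>0$, $\tau\in(0,1]$ and $\vartheta\in\R^p$.

\begin{lemma}\label{lem.mix}
Let $(\ell_u,d_u)$ be a measurable family of normal pairs, with the $\ell_u$ uniformly bounded below. Let $\mu$ be a nonzero $\sigma$-finite measure such that $\int e^{-\ell_u}\rd\mu<\infty$ on $\Z$, the function $h=\operatorname{ess\,inf}_u\ell_u$ has null level sets, and
\begin{equation}\label{finite}
\iint\|\td-d_u\|^2e^{-\ell_u}s^{n/2-1}\rd z\rd\mu<\infty.
\end{equation}
For large $\lambda$ let $\mu_\lambda$ have a density with respect to $\mu$ that lies between two fixed positive constants, and put
\[
m_\lambda=\int e^{-\lambda\ell_u}\rd\mu_\lambda,\qquad \bar d_\lambda=\frac1{m_\lambda}\int d_ue^{-\lambda\ell_u}\rd\mu_\lambda.
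\]
Then $\{h<c\}$ is rigid for $\td$ given $\cE$, provided that
\[
\lim_{\lambda\to\infty}e^{\lambda c}\int_{\{h<c\}\setminus\cE}\|\td-\bar d_\lambda\|^2m_\lambda s^{n/2-1}\rd z=0.
\]
\end{lemma}

\begin{proof}
Let $\delta'$ be at least as good as $\td$ and equal to it a.e.\ on $\cE$. For a normal pair, consider the proper prior with $\eta=2\lambda\kappa$ and $\theta\sim N_p(\vartheta,(1-\tau)(\eta\tau)^{-1}I_p)$. Its Bayes estimator is $d$, and its marginal density is proportional to $e^{-\lambda\ell}s^{n/2-1}$. Comparing Bayes risks gives, for every $u$,
\[
\int\|\delta'-d_u\|^2e^{-\lambda\ell_u}s^{n/2-1}\rd z\le\int\|\td-d_u\|^2e^{-\lambda\ell_u}s^{n/2-1}\rd z.
\]
Integrate with respect to $\mu_\lambda$. The right side is finite for $\lambda\ge1$, by \eqref{finite}. We may therefore cancel the variance of $d_u$ about $\bar d_\lambda$, and the integrals over $\cE$. The triangle inequality then gives
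\[
\int_{\Z\setminus\cE}\|\delta'-\td\|^2e^{\lambda c}m_\lambda s^{n/2-1}\rd z\le4\int_{\Z\setminus\cE}\|\td-\bar d_\lambda\|^2e^{\lambda c}m_\lambda s^{n/2-1}\rd z.
\]
On the right, the integral over $\{h<c\}$ tends to zero by hypothesis. On $\{h>c\}$, Jensen's inequality bounds the integrand by
\[
Cs^{n/2-1}\int\|\td-d_u\|^2e^{\lambda(c-\ell_u)}\rd\mu,
\]
so that part tends to zero by \eqref{finite} and dominated convergence. Since $e^{\lambda c}m_\lambda\to\infty$ on $\{h<c\}$, Fatou's lemma shows that $\delta'=\td$ a.e.\ there.
\end{proof}

The last lemma says that $e^{-\lambda V}$ is locally the Laplace transform of a positive measure, up to an exponentially small relative error. The proof combines the saddlepoint method of Daniels (1954) with a contour deformation of the kind used in analytic microlocal analysis (Sj\"ostrand, 1982).

\begin{lemma}\label{lem.saddle}
Let $V$ be real analytic near $u_0\in\R^k$, with negative definite Hessian, and put $\ell_u(z)=V(u)+\nabla V(u)\cdot(z-u)$. There are an open ball $O_0\ni u_0$, on which $V$ is strongly concave, and functions $b_\lambda$ on $O_0$, lying between two positive constants for all large $\lambda$, with the following property. For compact sets $Q\subset O_0$ and $Q_1\subset\operatorname{int}Q$ there is $\rho>0$ such that, uniformly for $z\in Q_1$,
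\begin{equation}\label{saddle}
\lambda^{k/2}\int_Q\nabla V(u)e^{-\lambda\{\ell_u(z)-V(z)\}}b_\lambda(u)\rd u=\nabla V(z)+O(e^{-\rho\lambda}).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to find a small compact neighbourhood $O_1$ of $u_0$, and such functions $b_\lambda$ on it, with
\begin{equation}\label{one}
\lambda^{k/2}\int_{O_1}e^{-\lambda\{\ell_u(z)-V(z)\}}b_\lambda(u)\rd u=1+O(e^{-\rho\lambda})
\end{equation}
uniformly for complex $z$ near $u_0$. Indeed, Cauchy's estimates allow us to differentiate \eqref{one}, which gives \eqref{saddle} with $O_1$ in place of $Q$, for $z$ in a small ball $O_0\subset O_1$. The integral over $O_1\setminus Q$ is exponentially small, because $\ell_u(z)-V(z)\ge C^{-1}\|u-z\|^2$ for real $z$.

Statement \eqref{one} is unaffected by adding an affine function to $V$ or by an affine change of variables. So assume that $u_0=0$ and that $\Psi=-V$ satisfies $\Psi(\zeta)=\frac12\sum\zeta_j^2+O(\|\zeta\|^3)$. Choose $\epsilon>0$ so that, for $u,y\in[-\epsilon,\epsilon]^k$, $\Psi$ is holomorphic near $u+iy$, $\Psi''(u)\ge I/2$, and
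\begin{equation}\label{realpart}
\operatorname{Re}\Psi(u+iy)\le\Psi(u)-\|y\|^2/4\le\|u\|^2-\|y\|^2/4.
\end{equation}
Choose $\beta>0$ with $32k\beta^2<\epsilon^2$, so small that $\nabla\Psi$ maps a neighbourhood $O_1\subset[-\epsilon,\epsilon]^k$ of $0$ diffeomorphically onto $[-\beta,\beta]^k$. With $\Gamma=i[-\epsilon,\epsilon]^k$, define
\[
g_\lambda(\xi)=\Bigl(\frac\lambda{2\pi i}\Bigr)^k\int_\Gamma e^{\lambda\{\Psi(\zeta)-\xi\cdot\zeta\}}\rd\zeta.
\]
This is real for real $\xi$, by conjugate symmetry.

We first show positivity. Let $\xi=\nabla\Psi(u)$ with $u\in O_1$, so that $\|u\|\le2\|\xi\|\le2\sqrt k\beta$. Shift $\Gamma$ to $u+\Gamma$, one variable at a time. On the connecting pieces $\|\operatorname{Im}\zeta\|\ge\epsilon$, so the real part of $\Psi(\zeta)-\xi\cdot\zeta$ is at most $6k\beta^2-\epsilon^2/4$. This is less than $-2k\beta^2\le\Psi(u)-\xi\cdot u$. Laplace's method on $u+\Gamma$, justified by \eqref{realpart}, therefore gives
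\[
g_\lambda(\xi)=\Bigl(\frac\lambda{2\pi}\Bigr)^{k/2}\{\det\Psi''(u)\}^{-1/2}e^{\lambda\{\Psi(u)-\xi\cdot u\}}\{1+o(1)\}
\]
uniformly on $O_1$. Hence $e^{\lambda\xi\cdot z}g_\lambda(\xi)\rd\xi=\lambda^{k/2}b_\lambda(u)e^{-\lambda\ell_u(z)}\rd u$, with $b_\lambda$ between two positive constants.

Next we compute the transform. Integrating first over $\xi$ gives
\begin{equation}\label{invert}
\int_{[-\beta,\beta]^k}e^{\lambda\xi\cdot z}g_\lambda(\xi)\rd\xi
=\frac1{(2\pi i)^k}\int_\Gamma e^{\lambda\Psi(\zeta)}\prod_{j=1}^k\frac{e^{\lambda\beta(\zeta_j-z_j)}-e^{-\lambda\beta(\zeta_j-z_j)}}{\zeta_j-z_j}\rd\zeta.
\end{equation}
Let $\Gamma_\pm$ be the polygonal path from $-i\epsilon$ to $i\epsilon$ through $\pm\beta/2-i\epsilon$ and $\pm\beta/2+i\epsilon$. In each variable, deform the path to $\Gamma_+$, and then move the term with $e^{\lambda\beta(\zeta_j-z_j)}$ to $\Gamma_-$. For small $z$ this produces a residue at $\zeta_j=z_j$.

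Taking the residue in every variable gives $e^{\lambda\Psi(z)}$. In each remaining term at least one variable lies on $\Gamma_\pm$. By \eqref{realpart}, such a variable contributes to the real part of the exponent at most $\lambda$ times
\[
(\operatorname{Re}\zeta_j)^2-(\operatorname{Im}\zeta_j)^2/4-\beta|\operatorname{Re}\zeta_j|+\beta|z_j|\le-\beta^2/4+\beta|z_j|.
\]
A variable set equal to $z_j$ contributes at most $\lambda|z_j|^2$. The denominators are bounded away from zero on $\Gamma_\pm$. So for small complex $z$, \eqref{invert} equals $e^{\lambda\Psi(z)}\{1+O(e^{-\lambda\beta^2/8})\}$, which is \eqref{one}.
\end{proof}

\section*{References}
\begingroup\small\parindent0pt\parskip3pt
Afriat, S. N. (1967). The construction of utility functions from expenditure data. \emph{Internat. Econom. Rev.} 8, 67--77.

Baranchik, A. J. (1970). A family of minimax estimators of the mean of a multivariate normal distribution. \emph{Ann. Math. Statist.} 41, 642--645.

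Berger, J. O. and Srinivasan, C. (1978). Generalized Bayes estimators in multivariate problems. \emph{Ann. Statist.} 6, 783--801.

Birnbaum, A. (1955). Characterizations of complete classes of tests of some multiparametric hypotheses, with applications to likelihood ratio tests. \emph{Ann. Math. Statist.} 26, 21--36.

Bochnak, J., Coste, M. and Roy, M.-F. (1998). \emph{Real Algebraic Geometry}. Springer, Berlin.

Brown, L. D. (1971). Admissible estimators, recurrent diffusions, and insoluble boundary value problems. \emph{Ann. Math. Statist.} 42, 855--903.

Brown, L. D. (1981). A complete class theorem for statistical problems with finite sample spaces. \emph{Ann. Statist.} 9, 1289--1300.

Brown, L. D. and Han, X. Optimal estimation of multidimensional normal means with an unknown variance. Manuscript, University of Pennsylvania.

Daniels, H. E. (1954). Saddlepoint approximations in statistics. \emph{Ann. Math. Statist.} 25, 631--650.

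Efron, B. and Morris, C. (1976). Families of minimax estimators of the mean of a multivariate normal distribution. \emph{Ann. Statist.} 4, 11--21.

Farrell, R. H. (1968). On a necessary and sufficient condition for admissibility of estimators when strictly convex loss is used. \emph{Ann. Math. Statist.} 39, 23--28.

Houthakker, H. S. (1950). Revealed preference and the utility function. \emph{Economica} 17, 159--174.

Hsuan, F. C. (1979). A stepwise Bayesian procedure. \emph{Ann. Statist.} 7, 860--868.

Maruyama, Y. and Strawderman, W. E. (2005). A new class of generalized Bayes minimax ridge regression estimators. \emph{Ann. Statist.} 33, 1753--1770.

Maruyama, Y. and Strawderman, W. E. (2020). Admissible Bayes equivariant estimation of location vectors for spherically symmetric distributions with unknown scale. \emph{Ann. Statist.} 48, 1052--1071.

Maruyama, Y. and Strawderman, W. E. (2021). Admissible estimators of a multivariate normal mean vector when the scale is unknown. \emph{Biometrika} 108, 997--1003. arXiv:2003.08571.

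Maruyama, Y. and Strawderman, W. E. (2023). On admissible estimation of a mean vector when the scale is unknown. \emph{Bernoulli} 29(1). arXiv:2102.12079.

Sacks, J. (1963). Generalized Bayes solutions in estimation problems. \emph{Ann. Math. Statist.} 34, 751--768.

Sj\"ostrand, J. (1982). Singularit\'es analytiques microlocales. \emph{Ast\'erisque} 95.

Stein, C. (1955). A necessary and sufficient condition for admissibility. \emph{Ann. Math. Statist.} 26, 518--522.

Stein, C. (1956). The admissibility of Hotelling's $T^2$-test. \emph{Ann. Math. Statist.} 27, 616--623.

Stein, C. (1981). Estimation of the mean of a multivariate normal distribution. \emph{Ann. Statist.} 9, 1135--1151.
\par\endgroup

\end{document}
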